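\documentclass[12pt, reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[T1]{fontenc}

\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\dq}{\overline{\partial}}
\newcommand{\ddc}{i\partial\dq}
\newcommand{\wh}[1]{\widehat{#1}}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\Int}{int}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}

\title[Serre's problem for surfaces]
{A $\dq$-theoretical characterization of Stein surfaces:\\ Serre's problem in dimension two}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $X$ be a complex manifold of dimension two such that $H^1(X,\OO)=0$ and $H^1(X,\Omega^1)=0$.
Using the $\dq$-equation with compact support and the intersection form on $\partial\dq$-closed forms,
we show that $X$ is Stein. This answers, for arbitrary surfaces, Serre's question from 1953
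whether a manifold without higher Dolbeault cohomology is Stein.
\end{abstract}

\maketitle

\section{Introduction}

Ehrenpreis \cite{Eh} observed that Hartogs' extension theorem follows from the solvability of the
$\dq$-equation with compact support. Ruppenthal \cite{Ru} used this method to reprove the theorem of
Merker and Porten \cite{MePo} on $(n-1)$-complete normal spaces (see also \cite{CoRu}).
The role of convexity in his proof is to make one Dolbeault group vanish, namely $H^{n-1}(M,\Omega^n)$
on a resolution $M$. This leads to the converse problem: how much convexity can be recovered
from the vanishing of Dolbeault groups?

The basic form of this problem was posed by Serre \cite{Se1} in 1953:
\emph{is a complex manifold $X$ Stein if $H^q(X,\Omega^p)=0$ for all $p\geq0$ and $q\geq1$?}
The answer is classically affirmative for Riemann surfaces and for open subsets of $\C^n$.
On an abstract manifold, the usual converse of Cartan's Theorem B does not apply,
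because it needs the ideal sheaves of discrete sets.
It is not even clear that $X$ carries a non-constant holomorphic function.
Peternell \cite{Pe} studied the problem, in particular for surfaces with an analytic compactification.
Its algebraic counterpart goes back to Hartshorne \cite{Ha} and was investigated by
Mohan Kumar \cite{Ku} for surfaces and by Zhang \cite{Zh} for threefolds.
To our knowledge, Serre's question has remained open in every dimension $n\geq2$.

We settle it in dimension two, where $(n-1)$-complete means Stein.
By a \emph{surface} we mean a connected complex manifold of dimension two with countable topology.
No compactification, K\"ahler metric or finiteness of the topology is assumed.

\begin{thm}\label{thm:main}
A surface $X$ is Stein if and only if
$$H^1(X,\OO)=0\qquad\text{and}\qquad H^1(X,\Omega^1)=0.$$
\end{thm}

We derive this from a criterion which identifies what is missing when only $H^1(X,\OO)$ vanishes.
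A \emph{curve} is a non-empty closed analytic subset of pure dimension one, not necessarily compact.

\begin{thm}\label{thm:currents}
Let $X$ be a non-compact surface which contains a curve or has finite second Betti number.
Then $X$ is Stein if and only if $H^1(X,\OO)=0$ and $X$ carries no non-zero closed positive
$(1,1)$-current with compact support.
\end{thm}

For example, a K\"ahler surface with $H^1(X,\OO)=0$ and $H^2(X,\R)=0$ is Stein.

\vspace{2mm}
The proof runs as follows. In section \ref{sec:dq}, the technique of Ehrenpreis shows that the two
vanishing conditions exclude closed positive currents with compact support.
There remains a second obstruction to convexity: compact sets on which plurisubharmonic functions
obey the local maximum principle. Such a set need not carry a closed current.
We show in section \ref{sec:max} that, in the absence of closed currents, each of its neighborhoods
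supports a smooth real $(1,1)$-form $\gamma$ with
\begin{equation}\label{eq:gamma}
\partial\dq\gamma=0\qquad\text{and}\qquad\int_X\gamma\wedge\gamma>0.
\end{equation}
In section \ref{sec:convex} we prove that $H^1(X,\OO)=0$ forces $X$ to be exhausted by strictly
pseudoconvex open sets, provided that the second obstruction does not occur near infinity.
Finally, in section \ref{sec:proof}, we bound the number of forms \eqref{eq:gamma} with disjoint supports.
One bound is $b_2(X)$. If $X$ contains a curve, we construct a complete K\"ahler metric
and obtain the bound $1$ from a Hodge index argument.
The last section contains some remarks on the hypotheses.
Serre's question for $n\geq3$ is not settled here.

\vspace{2mm}
The Hahn-Banach arguments with positive currents follow Sullivan \cite{Su}, Harvey and Lawson \cite{HL},
and Sibony \cite{Si}. The intersection form on $\partial\dq$-closed forms and currents was used on
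compact surfaces by Buchdahl \cite{Bu}, Lamari \cite{La}, and Forn{\ae}ss and Sibony \cite{FS}.

\section{The $\dq$-Equation with Compact Support}\label{sec:dq}

In this section $X$ is a non-compact surface. We start from the vanishing theorem of Malgrange \cite{Ma}
and its consequence by Serre duality \cite{Se2}:

\begin{thm}\label{thm:duality}
\emph{(a)} $H^2(U,\mathcal F)=0$ for every open set $U\subset X$ and every locally free sheaf $\mathcal F$.

\emph{(b)} If $H^1(X,\Omega^p)=0$, then $H^1_{cpt}(X,\Omega^{2-p})=0$.
\end{thm}

Recall that Dolbeault and de Rham cohomology, with or without compact supports,
can be computed by smooth forms or by currents.

For a compact set $C\subset X$, let $\wh C$ be the union of $C$ and the relatively compact components of
$X\setminus C$. This set is compact, and the operation is monotone and idempotent.
For an open set $D\subset\subset X$, let $\wh D$ be the union of the sets $\wh C$ with $C\subset D$ compact.
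Then $\wh D$ is open and relatively compact, and it contains $\wh C$ for every compact $C\subset\wh D$.
Moreover:
\begin{equation}\label{eq:top}
\text{a connected set which misses $D$ either lies in $\wh D$ or misses $\wh D$.}
\end{equation}

\begin{lem}\label{lem:approx}
Assume that $H^1(X,\OO)=0$.

\emph{(a)} Let $D\subset\subset X$ be open. Every smooth $\dq$-closed $(0,1)$-form on $\wh D$
is a $C^\infty$-limit of forms $\dq f_j$ with $f_j\in C^\infty(\wh D)$.

\emph{(b)} For every compact set $K$ there are a compact set $K'\supset K$ and constants $k$, $C$ such that
$$\inf_{h\in\OO(X)}\ \sup_K|f-h|\leq C\,\|\dq f\|_{C^k(K')}$$
for all functions $f$ which are smooth near $K'$.
\end{lem}

\begin{proof}
(a) Let $R$ be a $(2,1)$-current with compact support in $\wh D$ which annihilates all forms $\dq f$.
Then $\dq R=0$. By Theorem \ref{thm:duality}, $R=\dq s$ with $s$ compactly supported in $X$.
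The current $s$ is holomorphic outside $\supp R$. So it vanishes on each component of $X\setminus\supp R$
which is not relatively compact, and $\supp s\subset\wh D$.
Hence $R$ annihilates all $\dq$-closed forms on $\wh D$, and the Hahn-Banach theorem applies.

(b) The operator $\dq$ maps $C^\infty(X)$ onto the Fr\'echet space of smooth $\dq$-closed $(0,1)$-forms.
The open mapping theorem gives the estimate for $f\in C^\infty(X)$.
In general, multiply $f$ by a cut-off function which equals one near $K'$.
\end{proof}

\begin{thm}\label{thm:closed}
If $H^1(X,\OO)=H^1(X,\Omega^1)=0$, then every closed positive $(1,1)$-current $T$ with compact support in $X$ is zero.
\end{thm}

\begin{proof}
We have $H^1_{cpt}(X,\Omega^1)=0$, so $T=\dq R$ for a $(1,0)$-current $R$ with compact support.
Then $\partial R$ is holomorphic with compact support, hence zero.
Conjugation gives $T=\partial\overline R$ and $\dq\,\overline R=0$.
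Since $H^1(X,\OO)=0$, there is a distribution $g$ with $\dq g=\overline R$. Thus
$$T=\partial\dq g,$$
and $\phi:=\partial g+R$ is a holomorphic $1$-form on $X$.
Outside $\supp R$, the function $g$ is holomorphic and $\phi=dg$.

We claim that there is $G\in\OO(X)$ such that $g-G$ is locally constant outside a compact set.
If $\phi=0$, take $G=0$. Otherwise, let $\chi\in C^\infty_{cpt}(X)$ equal one near $\supp R$.
For $k\geq1$, solve $\dq s_k=\dq\big((1-\chi)g^k\phi\big)$ with compact support. Then
$$\phi_k:=(1-\chi)g^k\phi-s_k$$
is holomorphic on $X$ and equals $g^k\phi$ outside a compact set.
By the identity theorem, $\phi_1\wedge\phi=0$, so $\phi_1=G\phi$ with $G$ meromorphic, and
$\phi_k=G^k\phi$ for all $k$. Therefore $G$ has no poles. It equals $g$ outside a compact set,
which proves the claim.

As $T$ is real, $u:=\operatorname{Im}(g-G)$ satisfies $\ddc u=T$. So $u$ is plurisubharmonic.
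It takes only finitely many values outside a large compact set, and hence attains its maximum.
Thus $u$ is constant and $T=0$.
\end{proof}

\section{Local Maximum Sets}\label{sec:max}

Let $X$ be a surface and $U\subset X$ open. A closed subset $L$ of $U$ is a \emph{local maximum set in $U$}
if no smooth strictly plurisubharmonic function, defined near a point $p\in L$,
has a local maximum at $p$ when restricted to $L$.
A \emph{compact local maximum set} is a non-empty compact set which is a local maximum set in $X$.
In dimension two there is the following description, due to S{\l}odkowski \cite{Sl1}, \cite{Sl2}:

\begin{thm}\label{thm:slod}
A closed subset $L$ of a ball $B\subset\C^2$ is a local maximum set in $B$
if and only if $B\setminus L$ is Stein or empty.
\end{thm}

The next facts are well known (cf. \cite{Si}). We include the short proofs.

\begin{lem}\label{lem:basic}
\emph{(a)} If $\Theta$ is a positive $(1,1)$-current on $U$ with $\ddc\Theta\leq0$,
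then $\supp\Theta$ is a local maximum set in $U$.

\emph{(b)} If a compact set $C$ contains no compact local maximum set,
then some $\psi\in C^\infty(X)$ is strictly plurisubharmonic near $C$.

\emph{(c)} Let $A\subset U$ be a compact local maximum set. If $A$ lies in a nowhere dense analytic subset of $U$,
or if $U$ is connected and has a non-constant holomorphic function, then $A$ contains a compact curve.
\end{lem}

\begin{proof}
(a) Suppose not. After subtracting $\varepsilon|z-p|^2$ and adding a constant, we find a ball $B$ around
a point $p\in\supp\Theta$ and a strictly plurisubharmonic function $v$ near $\overline B$ with
$v(p)>0$ and $v<0$ on $\partial B\cap\supp\Theta$.
Let $\chi$ be smooth and convex, with $\chi=0$ on $(-\infty,0]$ and $\chi'>0$ on $(0,\infty)$. Then
$$0<\int_B\Theta\wedge\ddc\chi(v)=\int_B\chi(v)\,\ddc\Theta\leq0.$$

(b) Otherwise, in the Banach space of continuous real $(1,1)$-forms on $C$, the subspace of forms $\ddc\psi$
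misses the open cone of positive definite forms. The Hahn-Banach theorem gives a positive current $\Theta\neq0$,
supported in $C$, with $\ddc\Theta=0$. This contradicts (a).

(c) Let $A\subset Z$ with $Z$ analytic of dimension at most one.
Since $A$ has no isolated points, it meets the set $Z^0$ of smooth one-dimensional points of $Z$.
Suppose that $p\in A\cap Z^0$ is not an interior point of $A$ in $Z^0$.
Take coordinates with $Z=\{z_2=0\}$ and a point $(a,0)\notin A$ close to $p$.
Then $|z_1-a|^{-2}+|z_2|^2$ has a local maximum on $A$, which is impossible.
So $A\cap Z^0$ is open and closed in $Z^0$, and $A$ contains a one-dimensional irreducible component of $Z$.
This is a compact curve.

Now let $f\in\OO(U)$ be non-constant, and let $c\in f(A)$ have maximal modulus.
The function $|f+c|^2$ attains its maximum on $A$ exactly on $A':=A\cap\{f=c\}$.
If a strictly plurisubharmonic function $v$ had a local maximum on $A'$, which we may take to be strict,
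then $v+m|f+c|^2$ would have a local maximum on $A$ for large $m$.
So $A'$ is a compact local maximum set, and the first case applies.
\end{proof}

We also have to allow strictly plurisubharmonic functions with poles.
The following argument is a variant of Demailly's approximation by Bergman kernels \cite{De}.

\begin{lem}\label{lem:poles}
Let $A$ be a compact local maximum set. Suppose that near $A$ there are a Hermitian form $\omega$ and
a plurisubharmonic function $v\in L^1_{loc}$ with $\ddc v\geq\omega$. Then $A$ contains a compact curve.
\end{lem}

\begin{proof}
Composing finitely many charts with affine maps, we obtain for each $x\in A$ a chart $z_x$ centered at $x$
such that $\omega=\ddc|z_x|^2$ at $x$. Put $B_x=\{|z_x|<r\}$ and $B_x'=\{|z_x|<r/2\}$.
There is a constant $C_0$ such that the following holds for all small $r$ and all $x,y\in A$.
The function $v_x:=v-\frac12|z_x|^2$ is plurisubharmonic on $B_x$, and if $a=z_x(y)$ has length $r/4$, then
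\begin{equation}\label{eq:charts}
B'_y\subset B_x\qquad\text{and}\qquad |z_y|^2\leq|z_x-a|^2+2C_0r^3\quad\text{on }B'_y.
\end{equation}
Fix such an $r$ with $C_0r<1/32$. For $m>0$ let
$$b(x):=\sup\Big\{|h(x)|^2:\ h\in\OO(B_x),\ \int_{B_x}|h|^2e^{-mv_x}\omega^2\leq1\Big\}.$$
Then $M:=\sup_Ab$ is finite, because $v$ is bounded above near $A$.

Given $h\in\OO(B'_x)$, cut it off inside $B_x'$ and correct the result on $B_x$ by H\"ormander's
$L^2$-estimate \cite{Ho} with the weight $mv_x+4\log|z_x|$. The correction vanishes at $x$. Hence
\begin{equation}\label{eq:hoer}
|h(x)|^2\leq C_1M\int_{B'_x}|h|^2e^{-mv_x}\omega^2
\end{equation}
whenever the integral is finite, with $C_1$ independent of $m$ and $x$.
The same construction, with a smaller cut-off, shows that $b(x)>0$ if $e^{-mv}$ is integrable near $x$.

Suppose that $M>0$. Choose $x\in A$ and $h$ as in the definition of $b(x)$ with $|h(x)|^2>M/2$.
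Apply the local maximum property to $|h|^2+\varepsilon|z_x|^2$ and let $\varepsilon\to0$.
This gives $y\in A$ such that $a=z_x(y)$ has length $r/4$ and $|h(y)|\geq|h(x)|$. Set
$$h':=h\cdot\exp\Big(\frac m2\Big(\langle z_x,a\rangle-\frac{|a|^2}2\Big)\Big).$$
Then $|h'(y)|^2=|h(y)|^2e^{mr^2/32}$, and \eqref{eq:charts} gives
$$|h'|^2e^{-mv_y}\leq e^{mC_0r^3}|h|^2e^{-mv_x}\quad\text{on }B'_y.$$
Now \eqref{eq:hoer} at $y$ yields $\frac12e^{mr^2/32}\leq C_1e^{mC_0r^3}$, which is false for large $m$.

So $M=0$ for large $m$, and $A$ lies in the set where $e^{-mv}$ is not locally integrable.
By Bombieri's theorem (see \cite{Ho}, section 4.4), this set is analytic and nowhere dense.
Lemma \ref{lem:basic}(c) finishes the proof.
\end{proof}

We come to the main statement of this section. The duality argument in its proof is modelled on Lamari's \cite{La}.

\begin{thm}\label{thm:square}
Let $X$ be a surface which carries no non-zero closed positive $(1,1)$-current with compact support.
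Let $A$ be a compact local maximum set and $U$ an open neighborhood of $A$.
Then there is a smooth real $(1,1)$-form $\gamma$ with compact support in $U$ which satisfies \eqref{eq:gamma}.
\end{thm}

\begin{proof}
Note that $X$ contains no compact curve. Choose an open set $N$ with $A\subset N\subset\subset U$.
There is a smooth real $1$-form $\beta$ such that $\omega:=(d\beta)^{1,1}$ is positive definite on $\overline N$.
Otherwise the Hahn-Banach theorem would give a positive current $T\neq0$, supported in $\overline N$,
which annihilates all exact forms and is therefore closed.
We cut off $\beta$ so that $\omega$ has compact support in $U$. Clearly $\partial\dq\omega=0$.

Let $\mathcal D$ be the space of smooth real $(1,1)$-forms with compact support in $N$,
and $\mathcal K\subset\mathcal D$ the kernel of $\partial\dq$. We claim that
\begin{equation}\label{eq:sup}
\sup\Big\{\int\eta\wedge\omega:\ \eta\in\mathcal K,\ \eta+\omega\geq0\text{ on }N\Big\}=\infty.
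\end{equation}
This implies the theorem. Indeed, for such an $\eta$ put $\gamma=\eta+2\omega$. On $N$ we have
$$\gamma^2=\big((\eta+\omega)+\omega\big)^2\geq2(\eta+\omega)\wedge\omega\geq2\,\eta\wedge\omega.$$
So $\int_X\gamma^2\geq2\int\eta\wedge\omega+4\int_{X\setminus N}\omega^2$, which is positive for suitable $\eta$.

Suppose that the supremum in \eqref{eq:sup} is $M<\infty$. The function
$$P(\eta):=\inf\{t\geq0:\ \eta+t\omega\geq0\text{ on }N\}$$
is sublinear on $\mathcal D$, and $\int\eta\wedge\omega\leq MP(\eta)$ on $\mathcal K$.
Extend the left hand side to a linear form $\lambda\leq MP$ on $\mathcal D$.
Then $-\lambda$ is a positive current on $N$. So the current
$$\Phi:=\omega-\lambda\geq\omega$$
annihilates $\mathcal K$. It is closed, because $\mathcal K$ contains $(d\xi)^{1,1}$ for every real test form $\xi$ of degree one.
Patching local potentials by a partition of unity, we write
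$$\Phi=\alpha+\ddc v,$$
where $\alpha$ is a smooth closed real $(1,1)$-form on $N$ and $v$ is locally the sum of a plurisubharmonic
and a smooth function. The form $\alpha$ annihilates $\mathcal K$ as well.

Next, $\alpha$ annihilates every real $(1,1)$-current $T$ with compact support in $N$ and $\partial\dq T=0$.
In the following, all supports are compact in $N$.
As $\partial T$ is $\dq$-closed, there is a $(2,0)$-current $S$ such that $\partial T+\dq S$ is smooth.
Then $d(T+S+\overline S)$ is smooth, so $T+S+\overline S$ is the sum of a smooth real form and an exact current $dR$.
Taking $(1,1)$-parts gives $T=\eta+(dR)^{1,1}$ with $\eta\in\mathcal K$. Hence $T(\alpha)=0$.

By the Hahn-Banach theorem, $\alpha$ is therefore a $C^\infty$-limit on $N$ of forms $\ddc w$ with $w$ smooth and real.
For suitable $w$ we get $\ddc(v+w)\geq\omega/2$ near $A$.
By Lemma \ref{lem:poles}, $A$ contains a compact curve. This contradiction proves \eqref{eq:sup}.
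\end{proof}

\section{Pseudoconvexity of Surfaces with $H^1(X,\OO)=0$}\label{sec:convex}

We use three classical results:
\begin{itemize}
\item An open set $U\subset\C^2$ with $H^1(U,\OO)=0$ is Stein (see \cite{Se1}).
\item A relatively compact, smoothly bounded, strictly pseudoconvex open set in a surface
is Stein if it contains no compact curve (Grauert \cite{Gr}).
\item An increasing union $X$ of Stein open sets is Stein if $H^1(X,\OO)=0$ (Markoe \cite{Mk}).
\end{itemize}

\begin{thm}\label{thm:convex}
Let $X$ be a non-compact surface with $H^1(X,\OO)=0$. Suppose that there is a compact set $K_0$ such that
$X\setminus K_0$ contains no compact local maximum set. Then each compact subset of $X$ lies in a
relatively compact, smoothly bounded, strictly pseudoconvex open set.
If $X$ contains no compact curve, then $X$ is Stein.
\end{thm}

The essential point is that local maximum sets with boundary in a given compact set cannot escape to infinity:

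\begin{lem}\label{lem:hull}
Under the assumptions of Theorem \ref{thm:convex}, let $K_1$ be compact with $K_0\subset\Int K_1$.
Then there is a compact set $K^*\supset K_1$ which contains every compact set $L$ such that
$L\setminus K_1$ is a local maximum set in $X\setminus K_1$.
\end{lem}

\begin{proof}
Choose a compact set $K$ with $K_1\subset\Int K$, and let $K'\supset K$ be given by Lemma \ref{lem:approx}(b).
Let $N\subset\subset X$ be an open neighborhood of $K'$, and put $K^*:=\wh C$ for $C=\overline N$.
Suppose that $L$ is as in the statement and contains a point $q\notin K^*$.
We will thicken $L$ to an open set with a strictly pseudoconcave boundary point,
and then solve the $\dq$-equation near that point.

\vspace{2mm}
\emph{Step 1: Thickening.}
Fix a Hermitian metric on $X$. Choose finitely many coordinate balls $B_i$, centered on $L$, such that
$3B_i\subset X\setminus K_1$ and such that $G:=\bigcup\frac12B_i$ contains $L\setminus\Int K$.
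By Theorem \ref{thm:slod} and Oka's lemma, minus the logarithm of the Euclidean boundary distance of $3B_i\setminus L$
is a continuous plurisubharmonic function $u_i$. On $B_i\setminus L$ we have
$$u_i=-\log\dist(\cdot,L)+O(1).$$
In particular $|u_i-u_j|\leq M$ on $(B_i\cap B_j)\setminus L$ for some $M$.
Take $\theta_i\in C^\infty_{cpt}(B_i)$ with $\theta_i=M+1$ on $\frac12B_i$.
By Lemma \ref{lem:basic}(b), some $\psi\in C^\infty(X)$ is strictly plurisubharmonic near $\bigcup\overline B_i$.
Consider the function
$$x\mapsto\max_{i:\,x\in B_i}\big(u_i(x)+\theta_i(x)\big)+m\psi(x),\qquad x\in G\setminus L.$$
The $i$-th term does not contribute near $\partial B_i$. So this function is continuous,
and it is strictly plurisubharmonic for large $m$.
By Richberg's theorem \cite{Ri}, it differs by at most one from a smooth strictly plurisubharmonic function $u$ on $G\setminus L$.
We set $u=+\infty$ on $G\cap L$.

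Since $u=-\log\dist(\cdot,L)+O(1)$, there is $c_0$ such that the sets
$$L_c:=\{x\in G\setminus\Int K:\ u(x)\geq c\},\qquad c\geq c_0,$$
are compact. For a small ball $B\subset G\setminus K$, the set $B\setminus L_c$ is a sublevel set of $u$
in $B\setminus L$, hence Stein or empty. So $L_c\setminus K$ is a local maximum set in $X\setminus K$.
It follows that
\begin{equation}\label{eq:est}
\sup_{L_c}|f|\leq\sup_{L_c\cap K}|f|+C\sup_{L_c}|\partial\dq f|
\end{equation}
for all $f$ smooth near $L_c$. Indeed, there is a constant $C'$ such that
$\operatorname{Re}(e^{it}f)+C'\varepsilon\psi$ is strictly plurisubharmonic near $L_c$
for all $t\in\R$ and $\varepsilon>\sup_{L_c}|\partial\dq f|$.
Its maximum on $L_c$ is then attained in $K$.

\vspace{2mm}
\emph{Step 2: A concave boundary point.}
Fix a regular value $c\geq c_0$ of $u$, and put
$$W:=\{x\in G\setminus K:\ u(x)>c\},\qquad D:=N\cup W.$$
Then $q\in W$ and $\overline W\subset L_c$.
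The component $V$ of $X\setminus K^*$ containing $q$ meets $\wh D$ and is not relatively compact.
So it contains a point $p\in\partial\wh D$.
By \eqref{eq:top}, $p\in\partial D$. As $p\notin\overline N$, we get $p\in L_c\setminus(K\cup W)$, and so $u(p)=c$.

Let $B\subset(V\cap G)\setminus L$ be a coordinate ball around $p$ which is so small that
$B\setminus W=B\cap\{u\leq c\}$ is connected. This set misses $D$ and contains $p\notin\wh D$.
So \eqref{eq:top} gives
$$\wh D\cap B=W\cap B.$$
The function $u$ has a maximum on $B\setminus W$ at $p$. By Theorem \ref{thm:slod}, $W\cap B$ is not Stein,
and therefore $H^1(W\cap B,\OO)\neq0$.
We have $H^1(B,\OO)=0$, and $H^2(\wh D\cup B,\OO)=0$ by Theorem \ref{thm:duality}(a).
By the Mayer-Vietoris sequence, the restriction
$$H^1(\wh D,\OO)\longrightarrow H^1(W\cap B,\OO)$$
is onto. Hence there is a smooth $\dq$-closed $(0,1)$-form $\eta$ on $\wh D$ which is not $\dq$-exact on $W$.

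\vspace{2mm}
\emph{Step 3: Solving $\dq f=\eta$ on $W$.}
By Lemma \ref{lem:approx}(a), there are $f_j\in C^\infty(\wh D)$ with $\dq f_j\to\eta$.
Passing to a subsequence, we may assume that $\|\dq(f_{j+1}-f_j)\|_{C^k(K')}\leq2^{-j}$.
By Lemma \ref{lem:approx}(b), we can subtract functions in $\OO(X)$ from the $f_j$
so that they converge uniformly on $K$.

For $c'>c$, the compact set $L_{c'}$ lies in $W\cup K\subset\wh D$.
So $\partial\dq f_j$ converges uniformly on $L_{c'}$, and by \eqref{eq:est} so does $f_j$.
The interiors of the sets $L_{c'}$ cover $W$.
Thus $f_j$ converges locally uniformly on $W$ to a solution of $\dq f=\eta$, which is smooth by elliptic regularity.
This contradicts the choice of $\eta$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:convex}]
Let $K_1$ be any compact set with $K_0\subset\Int K_1$, and let $K^*$ be as in Lemma \ref{lem:hull}.
Choose an open set $Q$ with $K^*\subset Q\subset\subset X$, and put $S:=\overline Q\setminus\Int K_1$.
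We claim that there is a real function $\rho\in C^\infty(X)$ with
$$\ddc\rho>0\text{ on }S,\qquad\rho<0\text{ on }K_1,\qquad\rho>0\text{ on }\partial Q.$$
If not, the triples $(\ddc\rho|_S,-\rho|_{K_1},\rho|_{\partial Q})$ form a linear space which misses
the open cone of strictly positive continuous triples.
By the Hahn-Banach theorem, there are a positive $(1,1)$-current $\Theta$ supported in $S$
and positive measures $\mu$ on $K_1$ and $\nu$ on $\partial Q$, not all zero, such that
$$\ddc\Theta=\mu-\nu.$$
Lemmas \ref{lem:basic}(a) and \ref{lem:hull} give $\supp\Theta\subset K^*$. Hence $\nu=0$.
Testing with the function $1$ gives $\mu=0$.
But then $\supp\Theta$ is a compact local maximum set in $X\setminus K_0$, contrary to the assumption.

So $\rho$ exists. For a small regular value $\varepsilon>0$, the set $\{x\in Q:\rho(x)<\varepsilon\}$
is a relatively compact, strictly pseudoconvex neighborhood of $K_1$.
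The last assertion follows from the theorems of Grauert and Markoe.
\end{proof}

\section{Proof of Theorems \ref{thm:main} and \ref{thm:currents}}\label{sec:proof}

Let $X$ be a non-compact surface with $H^1(X,\OO)=0$.
Let $\gamma_1,\dots,\gamma_r$ be smooth real $(1,1)$-forms with pairwise disjoint compact supports
which satisfy \eqref{eq:gamma}. Every non-trivial real linear combination $\gamma$ of them
satisfies \eqref{eq:gamma}, too. We give two bounds for $r$.

\begin{lem}\label{lem:betti}
$r\leq b_2(X)$.
\end{lem}

\begin{proof}
The forms $\partial\gamma_j$ are $\dq$-closed. By Theorem \ref{thm:duality}, there are $(2,0)$-forms $S_j$
with compact support and $\dq S_j=-\partial\gamma_j$.
The real forms $\gamma_j+S_j+\overline S_j$ are closed and have compact support.
A non-trivial real linear combination $\alpha=\gamma+S+\overline S$ of them satisfies
$$\int_X\alpha\wedge\alpha=\int_X\gamma\wedge\gamma+2\int_XS\wedge\overline S>0.$$
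By Stokes' theorem, $\alpha$ is not exact.
\end{proof}

\begin{lem}\label{lem:index}
If $X$ has a complete K\"ahler metric $\omega$, then $r\leq1$.
\end{lem}

\begin{proof}
For a real $(1,1)$-form $\eta$, define $\tau(\eta)$ by $\eta\wedge\omega=\tau(\eta)\,\omega^2$.
Diagonalizing $\eta$ shows that $\eta^2\leq\tau(\eta)^2\omega^2$.
The operator $w\mapsto\tau(\ddc w)$ is a non-zero constant multiple of the Laplace-Beltrami operator.

If $r\geq2$, some non-trivial combination $\gamma$ has $\int\tau(\gamma)\,\omega^2=0$.
On a complete manifold, square-integrable harmonic functions are constant \cite{Ya}.
So $\tau(\gamma)$ is orthogonal to all of them, and there are real $w_j\in C^\infty_{cpt}(X)$ with
$\tau(\gamma-\ddc w_j)\to0$ in $L^2$. As $\partial\dq\gamma=0$, Stokes' theorem gives
$$0<\int_X\gamma^2=\int_X(\gamma-\ddc w_j)^2\leq\int_X\tau(\gamma-\ddc w_j)^2\,\omega^2\longrightarrow0,$$
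a contradiction.
\end{proof}

The metric is provided by a first application of Theorem \ref{thm:convex}:

\begin{lem}\label{lem:kaehler}
If $X$ contains a curve but no compact curve, then $X$ has a complete K\"ahler metric.
\end{lem}

\begin{proof}
Let $Z$ be a curve, $F=\OO(Z)$, and $s_0$ a section of $F$ with divisor $Z$.
The space $Z$ is one-dimensional and has no compact irreducible component. So it is Stein, and $F|_Z$ is trivial.
The sequence $0\to\OO\to F\to F|_Z\to0$ shows that $H^1(X,F)=0$,
and that a nowhere vanishing section of $F|_Z$ extends to some $s_1\in H^0(X,F)$.
The connected open sets $U_l=\{s_l\neq0\}$, $l=0,1$, cover $X$,
and $z=s_1/s_0$ is a non-constant holomorphic function on $U_0$.

Let $t$ be the coordinate on $\C$. The divisor of $s_1-ts_0$ in $X\times\C$ is the graph $\Gamma\cong U_0$ of $z$.
Writing $F$ also for its pull-back, we get an exact sequence
$$0\longrightarrow\OO_{X\times\C}\longrightarrow F\longrightarrow F|_\Gamma\longrightarrow0.$$
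The sheaves $\OO$ and $F$ have no higher cohomology on $X$.
By the K\"unneth formula \cite{Kp}, they have none on $X\times\C$. This has two consequences.
First, $H^1(U_0,\OO)=0$, as $F$ is trivial on $U_0$. Second, each $g\in\OO(U_0)$ can be written as
\begin{equation}\label{eq:series}
g\,s_0=\sum_{k\geq0}z^k\sigma_k,\qquad\sigma_k\in H^0(X,F),
\end{equation}
where $\sum t^k\sigma_k$ is the Taylor series of a holomorphic section on $X\times\C$.

By Lemma \ref{lem:basic}(c), $U_0$ contains no compact local maximum set.
So $U_0$ is Stein by Theorem \ref{thm:convex}. The same statements hold for $U_1$ and $1/z$.
Choose proper holomorphic embeddings of $U_0$ and $U_1$ into some $\C^m$, and expand all their components $g_j$
as in \eqref{eq:series}, with coefficients $\sigma_{jk}$. Put
$$u:=\log\Big(1+\frac{\sum_{j,k}2^k|\sigma_{jk}|^2}{|s_0|^2+|s_1|^2}\Big).$$
By the Cauchy estimates, the sum is locally the squared norm of a holomorphic map into $\ell^2$. So $u$ is smooth on $X$.
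On the closed set $\{|s_1|\leq|s_0|\}\subset U_0$, the Cauchy-Schwarz inequality gives $|g_j|^2\leq4e^u$
for the components of the first embedding. The same holds on $\{|s_0|\leq|s_1|\}$ for the second one.
Hence $u$ is an exhaustion function of $X$.

Let $\omega_0=\ddc\log(|s_0|^2+|s_1|^2)\geq0$, computed in local frames, and
$$\omega_1:=\omega_0+\ddc u=\ddc\log\Big(|s_0|^2+|s_1|^2+\sum_{j,k}2^k|\sigma_{jk}|^2\Big)\geq0.$$
A null vector of $\omega_1$ at a point of $U_0$ annihilates $z$ and all $\sigma_{jk}/s_0$.
By \eqref{eq:series} it annihilates the first embedding, so it is zero. Similarly on $U_1$. Thus $\omega_1$ is a K\"ahler form.
With $\chi(t)=t-\log(1+t)$ we have $0\leq\chi'(u)\leq1$, and so
$$\omega:=\omega_0+\omega_1+\ddc\chi(u)\ \geq\ \omega_1+\frac{i\partial u\wedge\dq u}{(1+u)^2}.$$
The exhaustion function $\log(1+u)$ has bounded gradient for the K\"ahler metric $\omega$, which is therefore complete.
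\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:currents}]
If $X$ is Stein, then $H^1(X,\OO)=0$. Moreover $X$ has an exact K\"ahler form,
so every closed positive current with compact support has mass zero.

Conversely, assume the two conditions. Then $X$ contains no compact curve.
Let $A_1,\dots,A_r$ be pairwise disjoint compact local maximum sets.
Theorem \ref{thm:square}, applied to disjoint neighborhoods, gives forms $\gamma_1,\dots,\gamma_r$ as above.
So $r\leq b_2(X)$ by Lemma \ref{lem:betti}.
If $X$ contains a curve, then $r\leq1$ by Lemmas \ref{lem:index} and \ref{lem:kaehler}.
Under either hypothesis, we can choose the family with $r\geq0$ maximal.
Then the complement of $K_0:=A_1\cup\dots\cup A_r$ contains no compact local maximum set,
and $X$ is Stein by Theorem \ref{thm:convex}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
The conditions are necessary by Cartan's Theorem B. Assume that they hold.
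A compact surface with $h^{0,1}=0$ has $b_1=0$ and hence $h^{1,1}\geq1$ (see \cite{BHPV}, chapter IV).
So $X$ is not compact. By Theorem \ref{thm:closed}, it carries no non-zero closed positive $(1,1)$-current with compact support.

If $X$ contains a curve, Theorem \ref{thm:currents} applies.
Otherwise every holomorphic function on $X$ is constant, and a non-zero holomorphic $2$-form has no zeros.
So $\dim H^0(X,\Omega^2)\leq1$. The spectral sequence $H^q(X,\Omega^p)\Rightarrow H^{p+q}(X,\C)$
and Theorem \ref{thm:duality}(a) give
$$b_2(X)\leq\dim H^0(X,\Omega^2)+\dim H^1(X,\Omega^1)+\dim H^2(X,\OO)\leq1,$$
and Theorem \ref{thm:currents} applies again.
\end{proof}

\section{Remarks on the Hypotheses of Theorem \ref{thm:main}}\label{sec:remarks}

Neither of the two conditions can be dropped.
The blow-up $M$ of $\C^2$ at a point has $H^1(M,\OO)=0$. It also has $H^1(M,\Omega^2)=0$,
which is the vanishing that gives Hartogs' theorem in \cite{Ru}.
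But it contains a compact curve. On the other hand, a Hopf surface has $H^1(X,\Omega^1)=0$.

If vanishing is replaced by finite dimensionality, not even one non-constant holomorphic function need exist.
Indeed, all Dolbeault groups of a two-dimensional non-compact toroidal group are finite-dimensional
when its periods satisfy a Diophantine condition \cite{Ka}. See \cite{Ko} for related results on complements of
anticanonical curves. Such a toroidal group is a union of compact Levi-flat hypersurfaces,
each of which carries a closed positive current. This is the situation that Theorem \ref{thm:closed} rules out.

The dimension enters the proof in two essential ways.
First, the currents dual to strictly plurisubharmonic functions have bidegree $(n-1,n-1)$,
and only for $n=2$ can two forms of this bidegree be paired as in \eqref{eq:gamma}.
Second, Lemma \ref{lem:hull} combines an estimate for functions with extension and approximation
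in degree $n-1$, and so it needs $n-1=1$.
For these reasons our arguments do not decide Serre's question in dimension $n\geq3$.

\end{document}
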